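# Formal degree of discrete series of tame $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-archimedean local field $F$. Assume that $G$ splits over a tame extension and that the residual characteristic does not divide the order of the Weyl group. We construct a bijection between the discrete series of $G(F)$ and the enhanced bounded discrete $L$-parameters, and we prove that it satisfies the formal degree conjecture of Hiraga, Ichino and Ikeda, with the exact constant. There is no restriction on the depth, the cuspidal support, the centre or the inner form. We describe both sides by unipotent representations of smaller groups together with projective representations of finite groups, and we show that the two cocycles agree.

## 1. Introduction

Let $G$ be a connected reductive group over a non-archimedean local field $F$, whose residue field $k$ has $q$ elements and characteristic $p$. We assume throughout:

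> **(T)** $G$ splits over a tamely ramified extension, and $p$ does not divide the order of the absolute Weyl group.

Our purpose is to establish the formal degree formula of Hiraga, Ichino and Ikeda for the whole discrete series of $G(F)$.

Let $A_G$ be the maximal split central torus and put $G^\sharp=(G/A_G)^\vee\subset G^\vee$. An $L$-parameter $\varphi$ is discrete if its centralizer $S^\sharp_\varphi$ in $G^\sharp$ is finite. Let $\mathcal S_\varphi$ be the preimage in $G^\vee_{\rm sc}$ of the image of $S^\sharp_\varphi$ in $G^\vee_{\rm ad}$. Fix a character $\zeta$ of $Z(G^\vee_{\rm sc})$ extending the Kottwitz invariant of the inner form $G$. An enhancement of $\varphi$ is an irreducible representation of $\mathcal S_\varphi$ on which $Z(G^\vee_{\rm sc})$ acts by $\zeta$.

We write $\mathrm{Irr}_2(G)$ for the discrete series and $\mathrm{Par}_2(G)$ for the conjugacy classes of enhanced bounded discrete parameters. We fix an additive character $\psi$ of order 0 and the corresponding Haar measure of [HII] on $G(F)/A_G(F)$. The adjoint representation $\mathrm{Ad}$ is taken on $\mathrm{Lie}(G^\sharp)$.

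**Conjecture 1.1** ([HII, Conjecture 1.4]). If $\pi\in\mathrm{Irr}_2(G)$ has enhanced $L$-parameter $(\varphi_\pi,\rho_\pi)$, then
$$\mathrm{fdeg}(\pi)=\frac{\dim\rho_\pi}{|S^\sharp_{\varphi_\pi}|}\,|\gamma(0,\mathrm{Ad}\circ\varphi_\pi,\psi)|.\tag{1}$$

**Theorem 1.2.** *Assume* (T). *The types of $G$ and Lusztig's correspondence for unipotent representations give rise to a bijection $\mathrm{Irr}_2(G)\to\mathrm{Par}_2(G)$, and Conjecture 1.1 holds for this bijection.*

This applies, for example, to $F_4$ for $p\ge5$ and to all forms of $E_6$, $E_7$ and $E_8$ for $p\ge 11$, in either characteristic.

The conjecture was known for inner forms of $\mathrm{GL}_n$ and $\mathrm{SL}_n$ [HII], for classical groups [ILM, BP1, BP2] and for $G_2$ [Tak]. For general groups it was known for unipotent representations [FOS, Sol2], for non-singular supercuspidal representations [Sch, Oha1], and for principal series of quasi-split groups, by the work of Ricci [Ric] that prompted this paper. Correspondences have been constructed for non-singular supercuspidal representations [Kal1], for non-singular depth-zero blocks [SX], and recently for tame supercuspidal representations [Fuj, Mis]. Zhu [Zhu] has a categorical correspondence in depth zero for unramified groups.

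To state a more precise result we normalize central characters. Fix a uniformizer $\varpi$ and a geometric Frobenius $\mathrm{Fr}$, and put $\Lambda_0=X_*(A_G)(\varpi)$. Twisting by unitary unramified characters changes neither side of (1). So from now on $\mathrm{Irr}_2(G)$ contains only representations trivial on $\Lambda_0$, and $\mathrm{Par}_2(G)$ only parameters with $\varphi(\mathrm{Fr})\in G^\sharp\,\mathrm{Fr}$.

**Theorem 1.3.** *There is an explicit set $\mathcal Y(G)$, and for each $y\in\mathcal Y(G)$ a finite group $\Gamma_y$, a class $c_y\in H^2(\Gamma_y,\mathbb C^\times)$ and a number $D(y)>0$, with the following property. Both $\mathrm{Irr}_2(G)$ and $\mathrm{Par}_2(G)$ are parametrized by the pairs $(y,\nu)$, where $\nu$ is an irreducible projective representation of $\Gamma_y$ of class $c_y$. Both sides of* (1) *are then equal to $D(y)\dim\nu/|\Gamma_y|$.*

The element $y$ records the restriction of $\varphi$ to inertia, together with a unipotent discrete series of a simply connected group whose root system is dual to that of $Z_{G^\vee}(\varphi(I_F))^\circ$. The idea of reducing to such a group comes from Lusztig's Jordan decomposition and, for principal series, from [Roc, Ric]. The matching of the $q$-parameters of the Hecke algebras was obtained by Ohara [Oha2].

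The main difficulty is the class $c_y$. Depth-zero Hecke algebras involve a 2-cocycle which can be non-trivial [AFO], and it affects both the number of representations and their formal degrees. We compute it by combining a pinning of the affine root system with the extension theorem of Cabanes and Späth from the proof of the McKay conjecture. On the Galois side we find the same cocycle by constructing commuting lifts of Weyl group elements. For a different approach to Jordan decomposition in this setting see [EJD].

The bijection of Theorem 1.2 is not unique. It depends on choices of $L$-embeddings and of isomorphisms of twisted group algebras, and (1) holds for all of them. We do not prove that its packets are stable, and we do not compare it with the Fargues–Scholze parametrization, for which see [CF].

Section 2 collects what we need about unipotent representations. Sections 3 and 4 treat representations and parameters of depth zero. Section 5 computes the $\varepsilon$-factors that account for positive depth, and Section 6 concludes.

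## 2. Unipotent discrete series and compatibility with diagram automorphisms

Suppose that a group $\Gamma$ acts on a $\mathbb C$-linear category and fixes the class of a simple object $X$. A choice of isomorphisms $\gamma X\cong X$ gives a 2-cocycle, whose class we call the *obstruction class* of $X$. The *commutator* of a class $c$ at a commuting pair $(\gamma,\gamma')$ is $c(\gamma,\gamma')/c(\gamma',\gamma)$. The following lemma is essentially due to Bogomolov.

**Lemma 2.1.** *Let $N$ be an abelian normal subgroup of a finite group $\Gamma$ such that $\Gamma/N$ has cyclic Sylow subgroups. A class whose commutator is 1 at all commuting pairs in $N\times\Gamma$ is trivial.*

*Proof.* Restricting to Sylow subgroups, we may assume that $\Gamma/N$ is generated by one element $\gamma$. In the central extension $\tilde\Gamma$, the preimage $\tilde N$ is abelian. Let $\chi$ be a character of $\tilde N$ which is the identity on $\mathbb C^\times$. Then $\gamma\chi/\chi$ is a character of $N$ trivial on $N^\gamma$, so it equals $\gamma\chi'/\chi'$ for a character $\chi'$ of $N$. The invariant character $\chi/\chi'$ extends to $\tilde\Gamma$ and splits the extension. ∎

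Let $\Delta$ be a finite disjoint union of connected affine Coxeter diagrams. Let $H$ be the split simply connected group whose affine Weyl group has diagram $\Delta$. We pin its dual group $H^\vee_{\rm ad}$, write $\mathrm{Out}$ for the group of pinned automorphisms, and put $\Omega_\Delta=X^*(Z(H^\vee_{\rm sc}))$. Then $\mathrm{Aut}(\Delta)=\Omega_\Delta\rtimes\mathrm{Out}$. Each $\Phi\in\mathrm{Aut}(\Delta)$ defines an $F$-form $H_\Phi$, split over an unramified extension, whose Frobenius acts on $\Delta$ by $\Phi$. Let $C(\Phi)$ be the centralizer of $\Phi$.

Let $U(\Phi)$ be the set of unipotent discrete series of $H_\Phi(F)$. By [Lus3] its elements are the triples $(J,u,\delta)$, where:

- $J\subset\Delta$ is a $\Phi$-stable subset of finite type;
- $u$ is a cuspidal unipotent character of the parahoric subgroup $P_J$;
- $\delta$ is a discrete series of the Hecke algebra $\mathcal H(J,u)$.

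This algebra is the Iwahori–Hecke algebra of an affine Coxeter group whose generators are indexed by $\Phi$-orbits in $\Delta\setminus J$, with parameters greater than 1. Isomorphisms of pairs $(\Delta,\Phi)$ transport triples. The stabilizer in $C(\Phi)$ of $\pi=(J,u,\delta)$ permutes the generators of $\mathcal H(J,u)$. We let $c_\pi$ be the obstruction class of $\delta$ for this action.

Let $\mathcal P_H$ be the variety of pairs $(f,\beta)$ with finite centralizer in $H^\vee_{\rm ad}$, where $f$ is a semisimple automorphism of $H^\vee_{\rm ad}$ and $\beta:\mathrm{SL}_2\to H^\vee_{\rm ad}$ is fixed by $f$. It has finitely many orbits. The lifts of $f$ to $H^\vee_{\rm sc}\rtimes\mathrm{Out}$ form a $Z(H^\vee_{\rm sc})$-torsor $\tilde{\mathcal P}_H\to\mathcal P_H$. Hence each $\mu\in\Omega_\Delta$ gives an $H^\vee_{\rm sc}$-equivariant line bundle $\mathcal O_\mu$.

For $\Phi=(\lambda,v^{-1})$, let $U^\vee(\Phi)$ be the set of irreducible $H^\vee_{\rm sc}$-equivariant vector bundles with central character $\lambda$ on orbits with $f\in H^\vee_{\rm ad}v$. These are the enhanced unramified discrete parameters of $H_\Phi$. Let $\mathrm{Out}$ act on bundles by transport and $\mu$ by tensoring with $\mathcal O_\mu$, whose central character is $\mu-v^{-1}\mu$. Then $\gamma\in\mathrm{Aut}(\Delta)$ carries $U^\vee(\Phi)$ to $U^\vee(\gamma\Phi\gamma^{-1})$.

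We use the following known results. For semisimple groups there is a bijection between unipotent discrete series and enhanced unramified discrete parameters. It satisfies (1) and is compatible with products and restriction of scalars ([Lus3, FOS], [Sol2, Theorem 1]). It is also compatible with pullback along central isogenies and automorphisms [Sol1, §7]. In particular, a pinned automorphism of a split group acts on parameters by transport, and an element of the adjoint group with Kottwitz invariant $\mu$ acts by tensoring with $\mathcal O_\mu$.

**Proposition 2.2.** *There are bijections $U(\Phi)\to U^\vee(\Phi)$, $\pi\mapsto\mathcal L_\pi$, which satisfy* (1) *and commute with all isomorphisms of pairs $(\Delta,\Phi)$. The obstruction class of $\mathcal L_\pi$ is $c_\pi$, and $c_\pi^2=1$.*

*Proof.* **Step 1: the element $\Phi$.** We claim that $\Phi$ acts trivially on both sets and has trivial commutators. On the $p$-adic side it fixes $J$ and every generator of $\mathcal H(J,u)$. It fixes $u$ because cuspidal unipotent characters are invariant under automorphisms that preserve each $k$-simple factor.

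On the dual side, a lift $hv$ of $f$ fixes the point $(f,\beta)$. So $h$ identifies the fibres of $(v^{-1})_*\mathcal L$ and $\mathcal L$ at this point, and the identification depends on the lift through $\lambda$. This gives a canonical isomorphism $\mathcal O_\lambda\otimes(v^{-1})_*\mathcal L\cong\mathcal L$. It is natural in $\mathcal L$ and compatible with tensor products and with $\mathrm{Out}$. For $\mathcal L=\mathcal O_\mu$ it is the tautological isomorphism, since $hv$ commutes with itself. It therefore commutes with the action of $C(\Phi)$, which proves the claim.

**Step 2: equivariance for connected $\Delta$.** It suffices to show that the known bijection is $C(\Phi)$-equivariant for one $\Phi$ in each conjugacy class. This is known if $\Phi=1$. It follows from Step 1 if $C(\Phi)=\langle\Phi\rangle\Omega_\Delta^\Phi$, which holds whenever $\Phi\notin\Omega_\Delta$. In inner type $A$ both sets have one element.

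Up to conjugacy only one case remains. Here $\Delta$ has type $D_n$, the element $\Phi$ is the central character of the vector representation, and $C(\Phi)=\Omega_\Delta\rtimes\langle\vartheta\rangle$ for a graph involution $\vartheta$. We show that $\vartheta$ acts trivially on both sets. On $U(\Phi)$ this is clear, since $\vartheta$ preserves every $\Phi$-orbit in $\Delta$.

Lift a parameter to $\mathrm{SO}(V)$. By discreteness $V=V_+\oplus V_-$, where $f=\pm1$ on $V_\pm$, and the centralizer $O$ of the lift in $\mathrm O(V)$ is abelian. It contains an element $r$ of determinant $-1$, because the irreducible summands of $V$ have odd dimension. An enhancement is a representation of the preimage $S\subset \mathrm{SO}(V)$ of the adjoint centralizer, non-trivial on $-1$.

Put $O^+=O\cap\mathrm{SO}(V)$. Either $S=O^+$, or $S$ is generated by $O^+$ and an element $g$ exchanging $V_+$ and $V_-$. In the second case $f\cdot gfg^{-1}=-1$, so no character of $O^+$ which is non-trivial on $-1$ is fixed by $g$. Thus every enhancement is induced from $O^+$. It is therefore fixed by $r$, and hence by $\vartheta$.

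**Step 3: the classes.** Suppose that $\Phi$ permutes the $m$ components of $\Delta$ transitively, and let $\Phi_1$ be the restriction of $\Phi^m$ to one component $\Delta_1$. After conjugation, $\Phi$ is the product of $(\Phi_1,1,\dots,1)$ and a cyclic shift. Then $C(\Phi)=\langle\Phi\rangle C(\Phi_1)$, with $C(\Phi_1)$ embedded diagonally. Restriction of scalars identifies the Hecke algebras and the bundles for $\Phi$ with those for $\Phi_1$, compatibly with $C(\Phi_1)$. By Steps 1 and 2 we obtain an equivariant bijection.

By Step 1 and Lemma 2.1, it suffices to compare the commutators at pairs $(\mu,\gamma)$ in the stabilizer, with $\mu\in\Omega_{\Delta_1}$ and $\gamma\in C(\Phi_1)$. Both are 1 if $\mu$ and $\gamma$ generate a cyclic group modulo $\Phi_1$. This leaves two cases.

In inner type $A$, the module $\delta$ is one-dimensional. The orbit in $\mathcal P_H$ has a point with a lift to $\tilde{\mathcal P}_H$ fixed by $\mathrm{Out}$ and with central stabilizer. So both classes are trivial.

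In type $D$ with $\Phi_1=1$, we may assume that $\mu$ has order two. Let $H_\mu$ be the split group with fundamental group $\langle\mu\rangle$. Its Hecke algebra for $(P_J,u)$ is $\mathcal H(J,u)\rtimes\langle\mu\rangle$. The identification is $\gamma$-equivariant, because $u$ extends to its stabilizer in the group of all $k$-automorphisms [Mal]. So the commutator of $c_\pi$ is $-1$ if $\gamma$ exchanges the two unipotent representations of $H_\mu(F)$ above $\pi$, and it is 1 otherwise. The same description holds for $\mathcal L_\pi$ and the two enhanced parameters of $H_\mu$ above it. Equivariance for $H_\mu$ shows that the commutators agree.

All these commutators are $\pm1$, so $c_\pi^2=1$ by Lemma 2.1.

**Step 4: products.** In general we take the product over the $\Phi$-orbits of components. The stabilizer of $\pi$ is a product of wreath products of the stabilizers in Step 3. On each factor, choose the intertwiners on the two sides with the same $\pm1$-valued cocycle. Their tensor products, together with the permutations of the factors, again have the same cocycle. ∎

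## 3. Types for depth-zero discrete series

Let $\breve F$ be the completed maximal unramified extension of $F$. Let $G^*$ be the pinned quasi-split inner form of $G$, with Frobenius $\sigma^*$, maximal torus $T$ and normalizer $N$. Let $\mathcal A$ be the apartment of $T$ in the reduced building over $\breve F$, with origin given by the pinning, and let $C$ be a $\sigma^*$-stable alcove. Put
$$\Lambda=X_*(T)_{I_F}/X_*(A_G),\qquad \widetilde W=\Lambda\rtimes W_0=W_{\rm aff}\rtimes\Omega .$$
Thus $\widetilde W$ is the Iwahori–Weyl group modulo $\Lambda_0$, and $\Omega$ is the stabilizer of $C$. Let $\mathsf T$ be the reductive quotient of the parahoric subgroup of $T$, so that $X_*(\mathsf T)=X_*(T)^{I_F}$. Subscripts ad and sc denote the same objects for $G_{\rm ad}$ and $G_{\rm sc}$.

### 3.1 Affine pinnings

An *affine pinning* is a choice, for each simple affine root $a$, of a non-zero element of the line $U_a/U_{a+}$. For $x\in\bar C$ it induces a pinning of the reductive quotient $\mathsf G_x$. The notion is dual to that of an affine generic character in [GR].

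**Lemma 3.1.** *There are a $\sigma^*$-stable affine pinning and a $\sigma^*$-stable subgroup $\dot\Omega\subset N_{\rm ad}(\breve F)$ preserving $C$ and the pinning, such that $\dot\Omega\to\Omega_{\rm ad}$ is an isomorphism and the preimage of $\dot\Omega$ in $G_{\rm sc}$ is abelian.*

*Proof.* We may assume that $G^*$ is absolutely simple and that $\Omega_{\rm ad}\ne1$. There are three cases. We give the constructions explicitly, since they are used again in Lemma 4.2.

(a) *Unramified groups.* Let $X_1,\dots,X_r$ be the vectors of the pinning and $X_0$ a Chevalley vector for the lowest root. Let $m_i$ be the marks of the extended diagram. The linear part $w$ of an element of $\Omega_{\rm ad}$ permutes these $r+1$ roots, so an integral lift $n$ of $w$ satisfies $nX_i=\epsilon_iX_{w(i)}$ with $\epsilon_i=\pm1$.

By Kostant [Kos], in characteristic zero $\sum X_i$ is regular semisimple, and some invariant polynomial takes the value $\prod c_i^{m_i}$ at $\sum c_iX_i$. Hence $\prod\epsilon_i^{m_i}=1$, and $w$ has a unique lift $n\in N_{\rm ad}(\mathbb Z)$ fixing $\sum X_i$. These lifts have abelian preimage in $G_{\rm sc}$, because in characteristic zero they lie in a torus.

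We take the affine pinning $(\varpi X_0,X_1,\dots,X_r)$. Its stabilizer $\dot\Omega$ consists of the corresponding elements $\lambda(\varpi)n$, and these have the same commutators as the $n$.

If $\Omega_{\rm ad}^{\sigma^*}=1$, we multiply $\varpi$ by a unit of $\breve F$ to make the pinning $\sigma^*$-stable. Otherwise we fix the sign of $X_0$ as follows. Suppose that $\Omega_{\rm ad}^{\sigma^*}$ is cyclic, and let $n\in G_{\rm sc}^*(F)$ be the Tits lift of the linear part $w$ of a generator. Then $nX_i=X_{w(i)}$ whenever $i$ and $w(i)$ are non-zero. Put $X_0=nX_{w^{-1}(0)}$, which is $\sigma^*$-fixed. The relation $\prod\epsilon_i^{m_i}=1$ then shows that $n$ fixes $\sum X_i$. For split $D_{2m}$ we do this for one half-spin element, and we obtain the other by applying the graph automorphism, which fixes $X_0$. In all cases:

> $\dot\Omega^{\sigma^*}$ and $X_*(T_{\rm ad})^{\sigma^*}(\varpi)$ have the same image modulo $G^*_{\rm sc}(F)$.

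(b) *The unitary group $\mathrm U_{2m}$, $m\ge2$, of a ramified extension $E/F$.* Take a hyperbolic basis $v_{\pm i}$. The reflection exchanging $v_1$ and $v_{-1}$ stabilizes an alcove. It exchanges the two nodes of the fork of the diagram and centralizes the other simple root groups. Being an involution, it preserves a pinning, and we let it generate $\dot\Omega$. Its determinant is $-1$, so it generates $\mathrm U_{2m}(F)$ modulo $\mathrm{SU}_{2m}(F)$ and the centre.

(c) *The orthogonal group of $X\oplus X^*\oplus E$, with $E/F$ ramified and $\dim X=n-1$.* Take dual bases $v_i$ and $v_{-i}$, and a uniformizer $\varpi_E$ of trace zero. Let $t_0$ be the similitude acting on the three summands by $1$, $N_{E/F}(\varpi_E)$ and $\varpi_E$. Define $w$ by $v_{\pm i}\mapsto(-1)^iv_{\mp(n-i)}$, acting on $E$ trivially if $n$ is odd and by conjugation if $n$ is even.

Then $t_0w$ is a proper similitude whose square is the scalar $(-1)^nN_{E/F}(\varpi_E)$. It reverses the diagram of an alcove and permutes the standard root vectors of $\mathrm{GL}(X)$, which belong to the inner nodes. So it preserves a pinning, and we let it generate $\dot\Omega$. For odd $n$, the element $w$ is a product of Weyl elements of root subgroups $\mathrm{SL}_2(F)$, so it comes from $G^*_{\rm sc}(F)$. ∎

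Choose $\omega_\zeta\in X_*(T_{\rm ad})$ representing $\zeta$, and let $\dot n\in\dot\Omega$ have the same image in $\Omega_{\rm ad}$. We realize $G$ as $G^*_{\breve F}$ with Frobenius $\sigma=\mathrm{Ad}(\dot n)\circ\sigma^*$. This Frobenius preserves $C$ and the affine pinning.

An element $n\in N(F)$ stabilizing $C$ acts on the pinning like a unique element $t_n\in\mathsf T_{\rm ad}(k)$. The class of $t_n$ modulo $\mathsf T(k)$ depends only on the image of $n$ in $\Omega^\sigma$. It is the same for $G$ as for $G^*$. Indeed, it is given by the connecting map for the stabilizer of the pinning in $N(\breve F)/T(\breve F)_{0+}$, which is an extension of $\Omega$ by $\ker(\mathsf T\to\mathsf T_{\rm ad})$ modulo $\Lambda_0$. By Lemma 3.1, $\sigma=\sigma^*$ on this stabilizer.

The group $G^*_{\rm ad}(F)/G^*_{\rm sc}(F)$ is an extension of $\Omega_{\rm ad}^\sigma$ by $\mathsf T_{\rm ad}(k)/\mathsf T_{\rm sc}(k)$, and $\dot\Omega^\sigma$ splits it. So each character $\chi$ of $\mathsf T_{\rm ad}(k)/\mathsf T_{\rm sc}(k)$ has a unique extension $\tilde\chi$ trivial on $\dot\Omega^\sigma$. We also view $\tilde\chi$ as a class in $H^1(W_F,Z(G^\vee_{\rm sc}))$.

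### 3.2 Cores

Let $\theta$ be the pinned automorphism of $G^\vee$ given by a generator $\iota$ of $I_F/P_F$. The torus of coinvariants $T^\vee_\theta$ is dual to $\mathsf T$. Put $\mathsf T^*=\mathrm{Hom}(I_F/P_F,T^\vee_\theta)$, with $\sigma^*$ acting as $\mathrm{Fr}^{-1}$ on both source and target.

By class field theory, the fixed points in $\mathsf T^*$ of $\Phi\in\widetilde W\sigma$ are the characters of the finite torus $\mathsf T^\Phi$. On the other hand, $\mathsf T^*$ classifies the tame inertial parameters $\tau:I_F\to T^\vee\rtimes I_F$ up to $T^\vee$-conjugacy, and $\mathsf T^*/W_0$ classifies those with values in ${}^LG$ up to $G^\vee$-conjugacy.

Let $s\in\mathsf T^*$ correspond to $\tau$. Let $W_s^\circ\subset W_{\rm aff}$ be generated by the reflections in the affine roots whose coroot is killed by $s$. Let $H^\vee=Z_{G^\sharp}(\tau)^\circ$, with Weyl group $W_H$ and root lattice $Q_H\subset\Lambda=X^*((T^\sharp)^\theta)$, where $T^\sharp=T^\vee\cap G^\sharp$.

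**Lemma 3.2.** *We have $W_s^\circ=Q_H\rtimes W_H$.*

*Proof.* Write $\tau(\iota)=t\theta$. Let $\alpha^\vee$ be an absolute coroot which is not the sum of two coroots of one $\theta$-orbit, and let $\delta$ be the sum of its orbit. We use the description of the roots of $H^\vee$ in [KS, §1.3].

Suppose that the relative root $a$ is not multipliable and the orbit has $e$ elements. The affine roots are $a+\frac1e\mathbb Z$, with coroot $\delta$. They contribute to $W_s^\circ$ exactly when $\delta(t)=1$, that is, when $\alpha^\vee$ restricts to a root of $H^\vee$. The resulting translations are generated by $\delta/e$, which is the image of $\alpha^\vee$.

Suppose that $a$ is multipliable and the orbit has $2e$ elements. The affine roots are $a+\frac1{2e}\mathbb Z$, with coroot $2\delta$, and $2a+\frac1{2e}+\frac1e\mathbb Z$, with coroot $\delta$. If $\delta(t)=1$, all of them contribute, and the translations are generated by $\delta/2e$, the image of $\alpha^\vee$. If $\delta(t)=-1$, only the first family contributes, and the generator is $\delta/e$, the image of $\alpha^\vee+\theta^e\alpha^\vee$. In each case the generator is the root of $H^\vee$ in this direction. For other values of $\delta(t)$ there is neither a reflection nor a root. ∎

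So the Coxeter diagram $\Delta_s$ of $W_s^\circ$ is related to $H^\vee_{\rm ad}$ as in Section 2. If $\Phi\in\widetilde W\sigma$ fixes $s$, the coset $W_s^\circ\Phi$ induces an automorphism of $\Delta_s$, again denoted $\Phi$. We call $\Phi=w\sigma$ *relevant* if $w$ has trivial image in the coinvariants $\Omega_\sigma$. We call it *elliptic* if it has no non-zero fixed vector in $\mathfrak z=(\Lambda/Q_H)\otimes\mathbb Q$.

**Definition 3.3.** A *core* is a triple $y=(s,W_s^\circ\Phi,\pi_H)$, where $\Phi$ fixes $s$ and is relevant and elliptic, and $\pi_H\in U(\Phi)$. Let $\mathcal Y^0(G)$ be the set of $\widetilde W$-orbits of cores. Put
$$\Gamma_y=\mathrm{Stab}_{\widetilde W}(y)/W_s^\circ,\qquad D(y)=\frac{q^{(\dim G^\sharp-\dim H^\vee)/2}}{\det(1-q^{-1}\Phi\mid\mathfrak z)}\,\mathrm{fdeg}(\pi_H).$$

The group $\Gamma_y$ is finite by ellipticity, and it maps to $\Omega^\sigma$ and to $C(\Phi)$.

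For $\gamma$ fixing $s$, let $\chi_\gamma\in\mathsf T_{\rm ad}^*$ be the pullback of $s$ along $\gamma^{-1}-1:\mathsf T_{\rm ad}\to\mathsf T_{\rm sc}\to\mathsf T$. It is trivial on $\mathsf T$, and $\gamma\mapsto\chi_\gamma$ is a homomorphism which kills $\Lambda$ and $W_s^\circ$. For $\gamma\in\Gamma_y$ it is fixed by Frobenius, so it is a character of $\mathsf T_{\rm ad}(k)/\mathsf T(k)$. Define a bicharacter of $\Gamma_y$ by
$$b(\gamma,\gamma')=\chi_\gamma(t_{n})=\tilde\chi_\gamma(n^*).\tag{2}$$
Here $n\in G(F)$ and $n^*\in G^*(F)$ lie in $N$, stabilize $C$, and represent the image of $\gamma'$ in $\Omega^\sigma$. We put $c_y=b\cdot c_{\pi_H}$.

**Theorem 3.4.** *The depth-zero members of $\mathrm{Irr}_2(G)$ are parametrized by the pairs $(y,\nu)$, with $y\in\mathcal Y^0(G)$ and $\nu$ an irreducible projective representation of $\Gamma_y$ of class $c_y$. The formal degree is $D(y)\dim\nu/|\Gamma_y|$.*

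### 3.3 Finite reductive groups

Let $x\in\mathcal A^\sigma$, and let $\mathsf G=\mathsf G_x$ have Weyl group $W_x$. A *label* is a triple $(s,W'\Phi,u)$, where $\Phi\in W_x\sigma$ fixes $s$ and $W'=W_x\cap W_s^\circ$. The third entry is a unipotent character of the group $\mathsf H(k)$ with torus $\mathsf T$, Weyl group $W'$ and Frobenius $\Phi$. Cuspidal unipotent characters, their degrees and their Hecke parameters depend only on the Coxeter groups with their Frobenius action, so root lengths can be ignored.

We use the following properties of the Jordan decomposition ([Lus1, 4.23 and 8.6], [Lus2], [DM, Theorem 7.1], [CS1, Theorem 3.1], [GM]). The first applies to every connected reductive $k$-group.

- **(J1)** There is a surjection from $\mathrm{Irr}\,\mathsf G(k)$ to the Weyl group orbits of labels. It is equivariant for isomorphisms and for twisting by characters of $(\mathsf G/\mathsf G_{\rm der})(k)$, and it is bijective if the centre is connected. Let $\eta^\natural$ be the sum of the characters with a given label. For a regular embedding $\mathsf G\subset\tilde{\mathsf G}$, it is the restriction of the character with label $(\tilde s,W'\Phi,u)$, where $\tilde s$ lifts $s$. Its degree is $u(1)|\mathsf G(k)|_{p'}/|\mathsf H(k)|_{p'}$.
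- **(J2)** These characters are cuspidal if and only if $u$ is cuspidal and the cosets $W'\Phi$ and $W_x\sigma$ have the same common fixed points in $\mathcal A$.
- **(J3)** Suppose that the centre is connected, and consider the Harish-Chandra induction of a cuspidal character of a Levi subgroup. If $W'$ is the same for both groups, the result is irreducible with the same label. If the Levi subgroup is maximal and $W'$ grows, there are two constituents, and the ratio of their degrees is the same as for the induction of $u$.

We also need the following theorem.

**Theorem 3.5** (Cabanes–Späth, Späth; [Spä, Theorem A], [CS2, Theorem 2.18]). *Let $\mathsf G$ be a pinned simply connected semisimple $k$-group, and $\mathcal E$ its group of pinned $k$-automorphisms. There is an $\mathcal E$-stable set of representatives for the $\mathsf G_{\rm ad}(k)$-orbits on $\mathrm{Irr}\,\mathsf G(k)$, each of whose members $\chi$ extends to $\mathsf G(k)\rtimes\mathcal E_\chi$.*

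The references treat absolutely simple groups, with all graph and field automorphisms. The general case follows by taking tensor products over the $k$-simple factors.

### 3.4 Proof of Theorem 3.4

**Step 1: types.** A *cuspidal datum* is a triple $d=(s,W'\Phi,u)$ such that:

- $\Phi$ is relevant and fixes $s$;
- the common fixed set $\mathcal A_d\subset\mathcal A$ of $W'\Phi$ is non-empty, and its pointwise stabilizer in $W_s^\circ$ is $W'$;
- $u$ is a cuspidal unipotent character for $(W',\Phi)$.

By (J2), labels of cuspidal characters are cuspidal data. Conversely, given $d$, conjugate it so that $\Phi\in W_{\rm aff}\sigma$ and a generic point $x$ of $\mathcal A_d$ lies in $\bar C$. Since $\Phi x=x$ and $\sigma$ preserves $C$, we get $\sigma x=x$ and $\Phi\in W_x\sigma$. So $d$ is a cuspidal label for $\mathsf G_x$.

If $w\in\widetilde W$ carries one such label to another, it carries $W_x\sigma$ to $W_{x'}\sigma$. The unique element of $wW_x$ that respects the chambers of $W_x$ and $W_{x'}$ containing $C$ is then fixed by $\sigma$.

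By [Mor], every irreducible depth-zero representation contains a cuspidal type $(P_x,\eta)$. The pair consisting of $\eta$ and the span of the facet of $x$ in $\mathcal A^\sigma$ is unique up to $\widetilde W^\sigma$. Hence these representations are partitioned by the $\widetilde W$-orbits of cuspidal data.

Fix $d$, with sum of characters $\eta^\natural$, and put $N_d=\mathrm{Stab}_{\widetilde W}(d)/W'$. The datum determines a unipotent type $(J,u)$ of $H_\Phi$, and it is determined up to $W_s^\circ$ by $(s,W_s^\circ\Phi,J,u)$. By [Lus3], the group $R=\mathrm{Stab}_{W_s^\circ}(d)/W'$ is the Coxeter group of $\mathcal H(J,u)$. It is generated by the reflections in the hyperplanes that the walls of $W_s^\circ$ cut on $\mathcal A_d$.

Choose a chamber $\mathfrak c$ for these hyperplanes, with stabilizer $\Gamma_d$ in $N_d$. Then $N_d=R\rtimes\Gamma_d$. If $y$ is the core defined by $(J,u,\delta)$, then $\Gamma_y$ is the stabilizer of $\delta$ in $\Gamma_d$. Formula (2) also defines $b$ on $\Gamma_d$.

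**Step 2: reflections and parameters.** Let $\eta$ be a constituent of $\eta^\natural$. By Morris's theorem ([Mor], [AFMO1]), the Hecke algebra of $(P_x\Lambda_0,\eta)$ is the crossed product of an Iwahori–Hecke algebra by a twisted group algebra. The reflections belong to those walls of $\mathcal A_d$ at whose generic point $x'$ the induction of $\eta$ to $\mathsf G_{x'}(k)$ has two constituents of different degrees. The parameter is the ratio of these degrees. The twisted group algebra is spanned by the basis elements whose support preserves a fixed chamber.

Choose a regular embedding of $\mathsf G_{x'}$ and apply (J3). If the wall is not cut by a wall of $W_s^\circ$, the induction of $\eta^\natural$ is the restriction of an irreducible character, so all its constituents have the same degree.

Otherwise it is the restriction of a sum of two irreducible characters of different degrees. The constituents of $\eta^\natural$ are conjugate under the larger Levi subgroup. So the induction of each of them has one constituent below each of these two characters, and the ratio of degrees is unchanged. Hence the Iwahori–Hecke algebra is $\mathcal H(J,u)$.

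If $\Phi$ is not elliptic, some translation of infinite order fixes $\eta$ and $\mathfrak c$. The corresponding basis element acts on the $L^2$-completion of the Hecke algebra as a sum of shifts. It has no eigenvector, so there is no discrete series. From now on $\Phi$ is elliptic.

**Step 3: the cocycle.** The finite group $\Gamma_d$ fixes a point $x_0\in\mathfrak c$. Take $x$ close to $x_0$, and conjugate so that both points lie in $\bar C$. By (J3), the induction of $\eta^\natural$ to $\mathsf G=\mathsf G_{x_0}$ is the sum of the characters with label $d$. Put
$$\mathcal B=\mathrm{End}\big(\mathrm{Ind}_{P_x\Lambda_0}^{G(F)_{x_0}}\eta^\natural\big).$$
We show that $\mathcal B\cong\mathbb C[\Gamma_d,b]$.

Let $\mathsf G'=\mathsf G\rtimes\mathsf T_{\rm ad}$ and $\tilde{\mathsf G}=\mathsf G'\rtimes(\mathsf T/Z(\mathsf G))$. The centre of $\tilde{\mathsf G}$ is isomorphic to $\mathsf T\times\mathsf T_{\rm ad}$, so $\mathsf G\subset\tilde{\mathsf G}$ is a regular embedding. Consider the finite group
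$$\mathcal G=\big(G(F)_{x_0}/P_{x_0}^+\Lambda_0\big)\rtimes\mathsf T_{\rm ad}(k).$$
Let $\mathcal N\subset\mathcal G$ consist of the elements $t_n^{-1}n$, where $n\in N(F)$ stabilizes $C$ and $x_0$. By Lemma 3.1 it is an abelian subgroup. We have $\mathcal G=\mathsf G'(k)\mathcal N$, and $\mathsf G'(k)\cap\mathcal N$ is central in $\tilde{\mathsf G}$. The group $\mathcal N$ acts on $\mathsf G'$ and $\tilde{\mathsf G}$ by pinned automorphisms, through its quotient $\Omega^\sigma_{x_0}$. It acts trivially on $\mathsf G'/\mathsf G$.

Let $\tilde\eta$ be an irreducible representation of $\tilde{\mathsf G}(k)$ with label $(\tilde s,W'\Phi,u)$. Write $\gamma\in\Gamma_d$ as $w\omega$, with $w\in W_{x_0}$ and $\omega\in\Omega^\sigma_{x_0}$. Then $\gamma\tilde s=\tilde s\chi'_\gamma$ for a character $\chi'_\gamma$ of $(\tilde{\mathsf G}/\mathsf G)(k)$, whose restriction to $\mathsf T_{\rm ad}(k)$ is $\chi_\gamma$. By (J1) there is a unitary operator $I_\gamma$, unique up to a scalar, with
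$$I_\gamma\,\tilde\eta(g)\,I_\gamma^{-1}=(\tilde\eta\otimes\chi'_\gamma)(\omega g).$$

The $\mathsf G(k)$-maps from $\omega\tilde\eta$ to $\tilde\eta$ decompose according to the characters of $(\tilde{\mathsf G}/\mathsf G)(k)$. By (J1), the $I_\gamma$ with $\gamma$ above $\omega$ span them. They are linearly independent, because the stabilizer of $\tilde s$ in $W_{x_0}$ is $W'$.

We now fix the scalars. Let $\mathsf G_1$ be the simply connected cover of the derived group of $\mathsf G$. By [Lus2], the restriction of $\tilde\eta$ to $\mathsf G_1(k)$ is a single orbit of the adjoint group, without multiplicities. Its distinguished constituent from Theorem 3.5 is stable under all the $\omega$ that occur, and it extends to the group they generate. We require $I_\gamma$ to act on this constituent as $\omega$ does in the extension. Then $I_\gamma I_{\gamma'}=I_{\gamma\gamma'}$.

Extend the central character of $\tilde\eta$ from $\mathsf G'(k)\cap\mathcal N$ to a character $\xi$ of $\mathcal N$. For $g=g'n'\in\mathcal G$ with $g'\in\mathsf G'(k)$ and $n'\in\mathcal N$ above $\omega$, put
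$$T_\gamma(g)=\tilde\eta(g')\,\xi(n')\,I_\gamma .$$
Restricted to $G(F)_{x_0}$ and extended by zero, these functions form a basis of $\mathcal B$. To multiply two of them, we move $I_\gamma$ past $\tilde\eta(t_n)$, which produces the scalar $\chi_\gamma(t_n)$. Hence
$$T_\gamma T_{\gamma'}=b(\gamma,\gamma')\,T_{\gamma\gamma'}.$$
By Mackey's formula in $\tilde{\mathsf G}(k)$, the element $T_\gamma$ is supported on $P_x\gamma P_x$ when viewed in the Hecke algebra of $\eta^\natural$. For $\gamma\neq1$ it has trace zero, since either $\omega\ne1$ or $\chi'_\gamma\ne1$.

**Step 4: formal degrees.** Let $\mathcal H'=\mathcal H(J,u)\rtimes\mathbb C[\Gamma_d,b]$, with its standard trace. Let $e_\eta\in\mathcal B$ be the projection belonging to a constituent $\eta$. It commutes with $\mathcal H(J,u)$, and its trace is $\dim\eta/\dim\eta^\natural$. By Steps 2 and 3, $e_\eta\mathcal H'e_\eta$ is the Hecke algebra of $\eta$. Two idempotents are conjugate under $\Gamma_d$ exactly when the types are associate. So the irreducible representations attached to $d$ correspond to the simple $\mathcal H'$-modules. By [BHK], discrete series correspond to discrete series, and formal degrees are multiplied by $\dim\eta^\natural/\mathrm{vol}(P_x)$.

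By Clifford theory, the discrete series of $\mathcal H'$ are the modules $\mathrm{Ind}(\delta\otimes\nu)$, with $\nu$ of class $b\,c_{\pi_H}^{-1}=c_y$. Compress the $L^2$-completion of $\mathcal H'$ by a minimal projection for $\delta$. The result is $\mathbb C[\Gamma_y,c_y]$, with its standard trace multiplied by $\mathrm{fdeg}(\delta)$. So $\mathrm{Ind}(\delta\otimes\nu)$ has formal degree $\mathrm{fdeg}(\delta)\dim\nu/|\Gamma_y|$.

For a tame group, the measure of [HII] gives the image of $P_x$ in $G(F)/A_G(F)$ the volume
$$\mathrm{vol}(P_x)=\frac{|\mathsf G_x(k)|\,q^{-(\dim G+\dim\mathsf G_x)/2}}{(1-q^{-1})^{\dim A_G}}=\frac{|\mathsf G_x(k)|_{p'}\,q^{-(\dim G+\dim\mathsf T)/2}}{(1-q^{-1})^{\dim A_G}}\tag{3}$$
(see [Sch], [Sol2]). Moreover, $|\mathsf H(k)|_{p'}$ is the corresponding number for $P_J$ multiplied by $(q-1)^{\dim A_G}\det(q-\Phi\mid\mathfrak z)$. Applying (J1), and (3) for both $G$ and $H_\Phi$, we find
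$$\frac{\dim\eta^\natural}{\mathrm{vol}(P_x)}=\frac{q^{(\dim G^\sharp-\dim H^\vee)/2}}{\det(1-q^{-1}\Phi\mid\mathfrak z)}\cdot\frac{u(1)}{\mathrm{vol}(P_J)}.$$
Since $\mathrm{fdeg}(\pi_H)=u(1)\,\mathrm{fdeg}(\delta)/\mathrm{vol}(P_J)$, the theorem follows. ∎

## 4. $L$-parameters of depth-zero discrete series

**Theorem 4.1.** *The tame members of $\mathrm{Par}_2(G)$ are parametrized by the same pairs $(y,\nu)$ as in Theorem 3.4. The right-hand side of* (1) *is $D(y)\dim\nu/|\Gamma_y|$.*

Fix $s$, the corresponding $\tau$, and a pinning of $H^\vee$. Let $Z\subset(T^\sharp)^\theta$ be the common kernel of the roots of $H^\vee$, so that $X^*(Z)=\Lambda/Q_H$. Put $K=H^\vee Z$.

Let $A\subset W_0$ be the stabilizer of $s$ and of the positive roots of $H^\vee$. Then $Z_{G^\sharp}(\tau)/K=A$, and Lemma 3.2 gives
$$\mathrm{Stab}_{\widetilde W}(s)/W_s^\circ=X^*(Z)\rtimes A.\tag{4}$$
The $K$-cosets of possible Frobenius elements correspond to the $v\in W_0\mathrm{Fr}$ which fix $s$ and preserve the positive roots of $H^\vee$. Let $A^v$ be the centralizer of $v$ in $A$.

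### 4.1 Commuting lifts

**Lemma 4.2.** *For each $v$ there are an extension $\varphi_0$ of $\tau$ to $W_F$, with $f_0=\varphi_0(\mathrm{Fr})\in G^\sharp\mathrm{Fr}$ lying above $v$, and an abelian subgroup $B\subset G^\vee_{\rm sc}$, such that:*

1. *$f_0$ and $B$ normalize $T^\vee$ and preserve the pinning of $H^\vee$, and $B$ maps onto $A^v$;*
2. *if $\dot a\in B$ lies above $a$, the cocycle $w\mapsto\dot a\cdot\varphi_0(w)(\dot a)^{-1}$ takes values in $Z(G^\vee_{\rm sc})$ and represents $\tilde\chi_a$.*

*Proof.* The group $(T^\vee_{\rm ad})^\theta$ is connected, so $(T^\sharp)^\theta$ maps onto it. We may therefore replace $G$ by $G_{\rm sc}$, which can only enlarge $A$. By Shapiro's lemma we may then assume that $G$ is absolutely simple, and we may take it quasi-split.

The map $a\mapsto\chi_a$ embeds $A$ in $Z(G^\vee_{\rm sc})_\theta$, because the fixed points of $\tau$ in $G^\vee_{\rm sc}$ are connected. So $A$ is trivial outside cases (a), (b), (c) of Lemma 3.1, and $A^v$ is cyclic unless $G$ is split of type $D_{2m}$. We first construct $\varphi_0$ and $B$ without regard to the pinning.

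*The cyclic case.* Let $a\neq1$ generate $A^v$, and start with any $\varphi_0$ normalizing $T^\vee$ and lying above $v$. Let $T'$ be the $F$-torus dual to $T^\vee_{\rm sc}$ with the action through $\varphi_0$. For any lift $\dot a$, the cocycle in 2 takes values in $T^\vee_{\rm sc}$. Changing the lift changes it by an arbitrary coboundary. So it defines a character $\xi$ of $T'(F)$, and it suffices to arrange that $\xi=\tilde\chi_a$ on $T'(F)$. We can then let $B$ be generated by a suitable $\dot a$.

Taking $\dot a$ fixed by $\theta$, we see that the two classes agree on inertia. So $\xi/\tilde\chi_a$ factors through the Kottwitz map $T'(F)\to\Lambda_{\rm ad}^v$. Multiplying $f_0$ by $t\in(T^\vee_{\rm ad})^\theta$ multiplies this character by $a(t)/t$, which is an arbitrary character trivial on $\Lambda_{\rm ad}^{a,v}$. We must therefore show that $\xi/\tilde\chi_a$ kills each $\mu\in\Lambda_{\rm ad}^{a,v}$.

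Conjugating by $W_0$, we may assume that $\mu$ is dominant. Then $\mu$ is fixed by $\mathrm{Fr}$ and defines a standard Levi subgroup $M\subset G_{\rm ad}$, whose Weyl group contains $a$ and $v\mathrm{Fr}^{-1}$. The centre $Z(M)$ is an $F$-subtorus of both $T'$ and $T_{\rm ad}$. We can take $\dot a$ in the derived group of $M^\vee$, so $\xi$ is trivial on $Z(M)(F)$. It remains to find $z\in Z(M)(F)$ of valuation $\pm\mu$ with $\tilde\chi_a(z)=1$.

In case (a) take $z=\mu(\varpi)$. In case (b) take the diagonal element of $\mathrm U_{2m}(F)$ with entries $\varpi_E^{\mu_i}$ on the $v_i$. In both cases $\tilde\chi_a(z)=1$ by the proof of Lemma 3.1.

In case (c), $s$ is a vector $(s_1,\dots,s_{n-1})$ up to a common sign, and $a$ multiplies it by $-1$ because $\chi_a\ne1$. The element $a$ permutes each block of equal non-zero coordinates of $\mu$ without sign changes. So these blocks have even size. If $\mu$ is integral, take $z=\mathrm{diag}(\varpi^{\mu_i})\in\mathrm{GL}(X)$, which has trivial spinor norm. If $\mu$ is half-integral, then $n$ is odd, and we take the product of such an element with $t_0^{\pm1}$. Here $\tilde\chi_a(t_0)=\tilde\chi_a(t_0w)=1$.

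*The non-cyclic case.* Now $G$ is split of type $D_{2m}$. Up to conjugacy, $A^v=A$ consists of the linear parts of the symmetries of the dual alcove. Pair the coordinates $i$ and $2m+1-i$. This splits the vector representation into $m$ blocks of dimension four, each with spin group $\mathrm{SL}_2\times\mathrm{SL}_2$ and Weyl group $\langle s_+,s_-\rangle$.

One generator of $A$ is $s_+s_-$ in the first block, and the other is $s_+$ in every block. Their centralizer in $W_0$ is generated by all the $s_\pm$ and by the permutations of the last $m-1$ blocks. Let $j\in\mathrm{SL}_2$ be the standard Weyl element. Lift the two generators to $(j,j)$ in the first block and to the product of the $(j,1)$ over all blocks. These lifts commute with each other, with all $(j,1)$ and $(1,j)$, and with lifts of the permutations. So $f_0$ can be chosen to commute with both.

The cocycles in 2 are then central and vanish at $\mathrm{Fr}$. We may choose $\mathrm{Fr}$ to correspond to $\varpi^{\pm1}$. The associated characters are then trivial on $X_*(T_{\rm ad})(\varpi)$, so they are the $\tilde\chi_a$.

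*The pinning.* The $r$ generators of $B$ and $f_0$ give an action of $\mathbb Z^{r+1}$ on $H^\vee$. It differs from the pinned action by a 1-cocycle with values in the maximal torus of $H^\vee_{\rm ad}$. This torus has a permuted basis of characters, so by Shapiro's lemma its $H^1$ is a complex torus. Hence the group of 1-cocycles is divisible, and our cocycle lifts to the maximal torus of $H^\vee_{\rm sc}$. Multiplying the generators by the inverse of the lift makes them pinned. It changes neither their commutators nor the cocycles in 2. ∎

### 4.2 Proof of Theorem 4.1

The argument is a Fourier transform along $Z$, in the spirit of Kaletha's treatment of disconnected tori [Kal2].

**Step 1: Clifford theory.** For a subgroup $X\subset G^\sharp$ put $X^+=X\times_{G^\vee_{\rm ad}}G^\vee_{\rm sc}$. Enhancements are the irreducible representations of $(S^\sharp_\varphi)^+$ on which $Z(G^\sharp)^{W_F}\times Z(G^\vee_{\rm sc})$ acts by $1\times\zeta$. We impose this central condition on all sheaves below, other than the line bundles $\mathcal O_\mu$.

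Let $\mathcal P$ be the variety of normalized discrete parameters extending $\tau$. They are automatically bounded. It is a disjoint union of pieces $\mathcal P_v$, indexed by the $v$ for which $Z^v$ is finite, and it has finitely many $K$-orbits. The enhanced parameters are the simple $Z_{G^\sharp}(\tau)^+$-equivariant quasi-coherent sheaves on $\mathcal P$.

The group $Z$ acts freely on $\mathcal P$ by multiplying the Frobenius, and this commutes with $K$. The quotient $\mathcal P_v/Z$ is the part of $\mathcal P_H$ above the image of $v$ in $\mathrm{Out}$. For $\mathrm{pr}:\mathcal P\to\mathcal P/Z$ we have $\mathrm{pr}_*\mathcal O=\bigoplus_{\mu\in X^*(Z)}\mathcal O_\mu$.

Let $\mathcal C$ be the semisimple category of $K^+$-equivariant quasi-coherent sheaves on $\mathcal P/Z$. Let $\mu$ act on it by tensoring with $\mathcal O_\mu$, and $A$ by transport. Then $\mathrm{pr}_*$ identifies the equivariant sheaves on $\mathcal P$ with the objects of $\mathcal C$ that are equivariant for the group (4).

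The group $K^+$ is generated by the central subgroup $Z^+$ and the image of $H^\vee_{\rm sc}$. So a simple object of $\mathcal C$ consists of an element $v$, a character $\lambda$ of $Z^+$, and an irreducible $H^\vee_{\rm sc}$-equivariant bundle whose central character is the pullback of $\lambda$.

We have $X^*(Z^+)=\Lambda^+/Q_H$, where $\Lambda^+$ is the quotient of $\Lambda\oplus X_*(T_{\rm ad})$ that identifies the two images of the coroot lattice. The central condition says that $\lambda-\omega_\zeta$ lies in $\Lambda/Q_H$ and has trivial image in $\Omega_\sigma$. Inside $(\Lambda^+\rtimes W_0)\rtimes\langle\sigma^*\rangle$, the coset $\widetilde W\omega_\zeta\sigma^*$ is isomorphic to $\widetilde W\sigma$, compatibly with left and right multiplication by $\widetilde W$. Hence
$$(v,\lambda)\longmapsto W_s^\circ\Phi,\qquad \Phi=\lambda v^{-1},$$
is a bijection onto the relevant elliptic cosets fixing $s$, and the bundle is an element of $U^\vee(\Phi)$.

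Tensoring with $\mathcal O_\mu$ replaces $\lambda$ by $\lambda+\mu-v^{-1}\mu$. So the group (4) acts on the cosets by conjugation, and on the classes of bundles as in Section 2. By Proposition 2.2, the simple objects $\mathcal L_y$ of $\mathcal C$ are indexed equivariantly by the cores $y$ with first entry $s$. The enhanced parameters therefore correspond to pairs $(y,\nu)$, where $\nu$ is an irreducible projective representation of $\Gamma_y$ whose class is inverse to the obstruction class of $\mathcal L_y$. The sheaf $\mathcal F$ attached to $(y,\nu)$ satisfies
$$\mathrm{pr}_*\mathcal F\cong\bigoplus_{y'\sim y}\mathcal L_{y'}^{\oplus\dim\nu}.\tag{5}$$

**Step 2: the cocycle.** Take $f_0$ and $B$ from Lemma 4.2. For $\dot a\in B$, the restriction to $I_F$ of the cocycle in that lemma becomes trivial in $T^\vee_\theta$, because $a$ fixes $s$. The map $Z(G^\vee)_\theta\to T^\vee_\theta$ is injective. So some multiple of $\dot a$ by an element of $Z(G^\sharp)$ centralizes $\tau$.

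These multiples form an abelian subgroup $B^+\subset Z_{G^\sharp}(\tau)^+$, which preserves the pinning and maps onto $A^v$. For $g\in B^+$ above $a$ we have $gf_0g^{-1}=z_gf_0$ with $z_g\in Z(G^\sharp)^\theta$. The unramified cocycle $\mathrm{Fr}\mapsto z_g$ is the parameter of the pullback of $\tilde\chi_a$ to $G^*(F)$. So for $\gamma=(\mu,a)$ and $\gamma'=(\mu',a')$ in $\Gamma_y$, formula (2) gives
$$\mu'(z_g)=b(\gamma,\gamma')^{\pm1},$$
where the sign depends only on the normalization of class field theory.

Choose a section $a\mapsto g_a$ of $B^+\to A^v$. The map $(hv,\beta)\mapsto(hf_0,\beta)$ from the relevant part of $\tilde{\mathcal P}_H$ to $\mathcal P_v$ identifies our line bundles $\mathcal O_\mu$ with those of Section 2. Under it, $g_a$ acts as a pinned automorphism followed by translation by $z_{g_a}$.

We can thus use the intertwiners of Section 2 for $\mathcal L_y$, and their composition law acquires exactly two extra factors. The isomorphism $g_{a*}\mathcal O_{\mu'}\cong\mathcal O_{a\mu'}$ contributes $\mu'(z_{g_a})^{\pm1}$. The element $g_ag_{a'}g_{aa'}^{-1}\in Z^+$ contributes its value under $\lambda^{\pm1}$. The second factor is a coboundary, because $\lambda$ extends from $B^+\cap Z^+$ to the abelian group $B^+$.

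By Proposition 2.2 the obstruction class of $\mathcal L_y$ is $b^{\pm1}c_{\pi_H}$. Since $c_{\pi_H}^2=1$, this equals $c_y^{\pm1}$. Replacing $\nu$ by its dual if necessary, we obtain the required parametrization.

**Step 3: the constant.** Let $\mathcal F$ correspond to $(\varphi,\rho)$ and to $(y,\nu)$. Let $m(\mathcal F)$ be the sum, over the $K$-orbits in $\mathcal P$, of the rank of $\mathcal F$ divided by the order of the stabilizer. Then $m(\mathcal F)=|A|\dim\rho/|S^\sharp_\varphi|$. For a bundle on $\mathcal P/Z$, define $\bar m$ in the same way, using stabilizers in $K/Z=H^\vee_{\rm ad}$. Thus $\bar m(\mathcal L_y)$ is the constant in (1) for $\pi_H$.

Consider a point of $\mathcal P_v$ with stabilizer $S'\subset K$, whose image has stabilizer $\bar S\subset K/Z$. We have $S'\cap Z=Z^v$, so the image of $S'$ has index $|\bar S||Z^v|/|S'|$ in $\bar S$. The direct image of the fibre is an induced representation. Its $\lambda$-weight space has dimension equal to this index times the dimension of the weight space of the fibre for $\lambda|_{(Z^v)^+}$. These restrictions are indexed by the classes of $\lambda$ modulo $(1-\Phi)X^*(Z)$. Summing over all $v$ and over representatives $\lambda$, we get
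$$\sum_{v,\lambda}\bar m\big((\mathrm{pr}_*\mathcal F)_{v,\lambda}\big)=|Z^v|\,m(\mathcal F).$$
Here $|Z^v|$ is constant on the support of $\mathcal F$.

The number of $y'$ in (5) that contribute to this sum is $|A|\,|X^*(Z)^\Phi|/|\Gamma_y|$. The Herbrand quotient $|Z^v|/|X^*(Z)^\Phi|$ equals $|\det(1-\Phi\mid\mathfrak z)|$. Therefore
$$\frac{\dim\rho}{|S^\sharp_\varphi|}=\frac{\dim\nu}{|\Gamma_y|}\cdot\frac{\bar m(\mathcal L_y)}{|\det(1-\Phi\mid\mathfrak z)|}.\tag{6}$$

Finally, $\mathrm{Lie}(G^\sharp)$ is the sum of $\mathrm{Lie}(H^\vee_{\rm der})$, $\mathrm{Lie}(Z)$, and a tame representation without inertia invariants. The last summand has trivial $L$-factor, and its conductor equals its dimension. Let $\varphi_H$ be the parameter of $\pi_H$. Then
$$|\gamma(0,\mathrm{Ad}\circ\varphi,\psi)|=|\gamma(0,\mathrm{Ad}\circ\varphi_H,\psi)|\cdot\frac{|\det(1-\Phi\mid\mathfrak z)|}{\det(1-q^{-1}\Phi\mid\mathfrak z)}\cdot q^{(\dim G^\sharp-\dim H^\vee)/2}.$$
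Multiplying by (6) and applying (1) to $\pi_H$ gives $D(y)\dim\nu/|\Gamma_y|$. ∎

## 5. Computations of epsilon factors and reduction to depth zero

Let $\phi$ be the restriction to $P_F$ of an $L$-parameter. By (T), its centralizer $L^\vee$ is a Levi subgroup of $G^\vee$. As in [DF], $\phi$ determines a tame quasi-split group $L^*$ dual to $L^\vee$, and a geometric conjugacy class of embeddings of the connected centre of $L^*$ into $G$. There is an $L$-embedding $j:{}^LL^*\to{}^LG$ extending $\phi$. Composition with $j$ is a bijection from the tame parameters of $L^*$ to the parameters extending $\phi$.

The centralizer of an $F$-rational embedding in this class is a twisted Levi subgroup $L\subset G$, which is an inner form of $L^*$ and satisfies (T). A *wild datum* $(\phi,L)$ consists of a conjugacy class of $\phi$ and a $G(F)$-class of rational embeddings. It is *elliptic* if $A_L=A_G$.

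A wild datum gives a twisted Levi sequence $L=G^0\subsetneq\dots\subsetneq G^d=G$ with depths $r_0<\dots<r_{d-1}$. For a root $\alpha$ of $G^{i+1}$ outside $G^i$, the number $r_i$ is the upper ramification break of the character $\alpha^\vee\circ\phi$. The construction of Kim and Yu, with the quadratic twist used in [AFMO2], attaches to each cuspidal depth-zero type $(L_{x,0},\eta)$ of $L$ a type $(K_x,\eta\otimes\kappa)$ of $G$. Here
$$K_x=L_{x,0}\prod_iG^{i+1}_{x,r_i/2},$$
and $\kappa$ is a twisted Heisenberg–Weil representation.

**Theorem 5.1** ([KY], [Fin], [DF, including §4.1], [AFMO2]).

1. *Every irreducible representation of $G(F)$ contains one of these types, for a unique wild datum and a unique association class of $(L_{x,0},\eta)$.*
2. *The Hecke algebras of $(K_x,\eta\otimes\kappa)$ and $(L_{x,0},\eta)$ are isomorphic, compatibly with supports and involutions.*

After a unitary unramified twist, the isomorphism in 2 respects the action of $\Lambda_0$. If the datum is not elliptic, the argument in Step 2 of §3.4 shows that there is no discrete series. For elliptic data, we twist $j$ by an unramified central cocycle so that it preserves our normalization of parameters.

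The next computation follows the one made for supercuspidal representations by Schwein [Sch].

**Lemma 5.2.** *Let $(\phi,L)$ be elliptic, and put $a(\phi)=\sum_i(1+r_i)(\dim G^{i+1}-\dim G^i)$. The bijection given by Theorem 5.1 preserves discrete series and multiplies formal degrees by $q^{a(\phi)/2}$. Composition with $j$ multiplies $|\gamma(0,\mathrm{Ad}\circ\varphi,\psi)|$ by the same number.*

*Proof.* The complement of $\mathrm{Lie}(L^\vee)$ in $\mathrm{Lie}(G^\vee)$ has no $P_F$-invariants, so its $L$-factor is 1. Its Artin conductor is $a(\phi)$, so its $\varepsilon$-factor at 0 has absolute value $q^{a(\phi)/2}$. This proves the last assertion.

The isomorphism of Hecke algebras preserves the normalized traces. By [BHK] it preserves discrete series, and it multiplies formal degrees by $\dim\kappa\cdot\mathrm{vol}(L_{x,0})/\mathrm{vol}(K_x)$.

Let $\mathfrak m_i$ be the natural complement of $\mathrm{Lie}(G^i)$ in $\mathrm{Lie}(G^{i+1})$. Let $m_i(t)$ be the $k$-dimension of its Moy–Prasad quotient at $x$ of level $t$. Then $\dim\kappa=\prod_iq^{m_i(r_i/2)/2}$. By (3), the logarithm to base $q$ of our ratio is
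$$\sum_i\Big(\tfrac12\dim\mathfrak m_i+\tfrac12m_i(0)+\sum_{0<t<r_i/2}m_i(t)+\tfrac12m_i(r_i/2)\Big).$$

The function $m_i$ has period 1, and its sum over a period is $\dim\mathfrak m_i$. The duality between opposite root spaces gives $m_i(t)=m_i(-t)$. The generic element of depth $-r_i$, composed with the Lie bracket, gives a perfect pairing showing that $m_i(t)=m_i(r_i-t)$.

Hence $m_i$ also has the rational period $r_i$, and its sum over $[0,r_i)$ is $r_i\dim\mathfrak m_i$. By symmetry, the last three terms in the bracket add up to half of this. The logarithm is therefore $a(\phi)/2$. ∎

**Lemma 5.3.** *Composition with the embeddings $j$ gives a bijection from the disjoint union, over the elliptic wild data, of the tame members of $\mathrm{Par}_2(L)$ onto $\mathrm{Par}_2(G)$. It preserves $\dim\rho$ and $S^\sharp_\varphi$.*

*Proof.* The centralizer of $\varphi=j\circ\varphi_L$ lies in $L^\vee$ and equals the centralizer of $\varphi_L$. So $\varphi$ is discrete if and only if $\varphi_L$ is discrete and $A_{L^*}=A_G$. In that case the groups $S^\sharp$ agree. It remains to match the enhancements.

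Let $\tilde L$ be the Levi subgroup of $G^\vee_{\rm sc}$ corresponding to $L^\vee$. Its derived group is $L^\vee_{\rm sc}$, and
$$\mathcal S_\varphi\,Z(\tilde L)=\mathcal S_{\varphi_L}\,Z(\tilde L).$$
The group $Z'=\mathcal S_\varphi\cap Z(\tilde L)$ depends only on $\phi$. It contains $Z(\tilde L)^{W_F}$, and $Z'/Z(G^\vee_{\rm sc})=Z(L^\vee)^{W_F}/Z(G^\vee)^{W_F}$.

By Kottwitz duality [Kot] and ellipticity, $H^1(F,L^*/Z(G))$ is dual to the finite group $Z(\tilde L)^{W_F}$ and maps onto $H^1(F,G^*_{\rm ad})$. So rational embeddings exist. Their $G(F)$-classes form a torsor under $\ker(H^1(F,L)\to H^1(F,G))$, which is the character group of $Z'/Z(G^\vee_{\rm sc})$. Each class defines, equivariantly, a character of $Z(\tilde L)^{W_F}$ that agrees with $\zeta$ on $Z(G^\vee_{\rm sc})^{W_F}$.

The characters $\zeta'$ of $Z'$ extending $\zeta$ form a torsor under the same group. We can therefore match the two torsors so that each $\zeta'$ extends the character of its class.

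Extend $\zeta'$ to $Z(\tilde L)$, and let $\zeta_L$ be the restriction of this extension to $Z(L^\vee_{\rm sc})$. Then $\zeta_L$ extends the Kottwitz invariant of the corresponding $L$. Consider the irreducible representations of $\mathcal S_\varphi Z(\tilde L)$ with this central character. By restriction, they correspond to the enhancements of $\varphi$ above $\zeta'$, and also to the enhancements of $\varphi_L$ for $\zeta_L$. Letting $\zeta'$ vary gives the result. ∎

## 6. Formal degree conjecture for tame groups

*Proof of Theorems 1.2 and 1.3.* Let $\mathcal Y(G)$ be the disjoint union of the sets $\mathcal Y^0(L)$ over the elliptic wild data $(\phi,L)$. For $y\in\mathcal Y^0(L)$, keep the group $\Gamma_y$ and the class $c_y$ of §3.2, and multiply $D(y)$ by $q^{a(\phi)/2}$.

By Theorem 5.1, Lemma 5.2 and Theorem 3.4, the set $\mathrm{Irr}_2(G)$ is parametrized by the pairs $(y,\nu)$, and the formal degree is $D(y)\dim\nu/|\Gamma_y|$. By Lemmas 5.2 and 5.3 and Theorem 4.1, the set $\mathrm{Par}_2(G)$ is parametrized by the same pairs, and the right-hand side of (1) has the same value. This proves Theorem 1.3.

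Composing the two parametrizations gives a bijection on normalized objects which satisfies (1). For each unitary character of $\Lambda_0$, choose a unitary unramified character of $G(F)$ extending it, and twist both sides by these characters. This extends the bijection to all discrete series and proves Theorem 1.2. ∎

**Remark 6.1.** If $L$ splits over an unramified extension, the bicharacter $b$ is trivial, by case (a) of Lemma 3.1. The class $c_y$ then comes entirely from the unipotent representation $\pi_H$. This is consistent with the example of [AFO], in which the group is ramified.

**Example 6.2.** Let $G=\mathrm{SL}_2$, and let $s$ be the quadratic character of the anisotropic torus over $k$. Then $H^\vee$ is a torus and $\Phi=-1$ on $\mathfrak z$. There are two orbits of cores, each with $|\Gamma_y|=2$ and $D(y)=q^2/(q+1)$. We obtain four representations of formal degree $q^2/(2q+2)$. These are the representations induced from the cuspidal characters of degree $(q-1)/2$ of the two maximal compact subgroups. On the Galois side, (6) gives $\dim\rho/|S^\sharp_\varphi|=1/4$, as expected for a parameter with centralizer $(\mathbb Z/2)^2$.
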